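# Exact dynamic LIS in Õ(n^{2/5}) time per update

Claude

*Autonomous unpublished manuscript*

**Abstract.** We maintain the exact length of a longest increasing subsequence (LIS) under insertions and deletions in Õ(n^{2/5}) worst-case time per update, with high probability of correctness. The best previous bound was Õ(n^{2/3}), due to Kociumaka and Seddighin. We also give a deterministic algorithm with worst-case update time Õ(√L + n^{1/3}), where L is the current LIS length.

## 1. Introduction

In *dynamic LIS*, a sequence undergoes insertions, deletions and substitutions at arbitrary positions. After each update we must report the length L of a longest strictly increasing subsequence. We write n for the current length of the sequence, and Õ hides factors polylogarithmic in n.

**Previous results.** Chen, Chu and Pinsker [CCP] gave a deterministic exact algorithm with update time Õ(L), which is linear in the worst case. Kociumaka and Seddighin [KS] gave a Monte Carlo exact algorithm with worst-case update time Õ(n^{2/3}). To our knowledge these are the best known exact bounds.

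A (1−ε)-approximation can be maintained in polylogarithmic time [GJ1]. Conditional polynomial lower bounds are known for weighted and range-query variants [GJ2]. Recent progress on range LIS [GGK, Ko, DD] concerns static sequences.

**New results.**

**Theorem 1.** For every constant c there is a randomized algorithm for dynamic LIS with worst-case update time Õ(n^{2/5}). For any fixed sequence of updates, each reported value is at most L, and equals L with probability at least 1−n^{−c}.

**Theorem 2.** There is a deterministic algorithm for dynamic LIS with worst-case update time Õ(√L + n^{1/3}). In particular, its update time is Õ(√n).

**Overview.** We view LIS as a longest-path problem in a grid and cut the grid into boxes with small LIS. There are three main steps.

1. The boundary-to-boundary distances of a box with LIS at most h can be updated in Õ(h) time, however many points the box contains (Section 3).
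2. An update changes the *differences* of the dynamic-programming table only along two monotone curves. Such a curve can be followed across a whole box in Õ(1) time (Sections 4 and 5).
3. The tables for W suitably ordered choices of source weights can share one representation. Updating a box then costs Õ(h+W) rather than Õ(hW) (Section 5).

Section 6 assembles the boxes, and Section 7 proves the theorems.

**Credits.** The random separating levels and the light/heavy distinction in Section 7 come from [KS]. Our arcs are Tiskin's seaweeds [T]. Our tokens are the second-class particles of Hammersley's process [CG]. The crossover tree follows [OvL, KMNS]. Lemma 4 uses the classical greedy rule for unit-time scheduling. Lemma 9 adapts Korogi's splicing technique [Ko], in the persistent form of [DD].

## 2. Preliminaries

We use a word RAM with constant-time comparisons of elements. A substitution is a deletion followed by an insertion. For a statement E, [E] is 1 if E holds and 0 otherwise.

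We freely use dynamic orthogonal range searching and point location among disjoint rectangles. On a grid of polynomial size these take Õ(1) deterministic worst-case time per operation or reported item. We keep memory in a path-copying search tree. At logarithmic cost, this lets us freeze any state and query it later.

**Epochs.** It suffices to give a structure that is built in Õ(n) time and supports the next G ≤ n/2 updates, called an *epoch*. Here G may depend on the sequence, but must change by at most a constant factor over G updates.

Standard staggered rebuilding [MS] then adds Õ(n/G) worst-case time per update. When a structure enters service, we freeze the sequence. During the next εG updates we build the successor and replay the missed updates on it at double speed. For a small constant ε, no structure outlives its epoch. Sequences of bounded length are handled directly.

**The grid.** Within an epoch we order the elements in two ways: by position, and by value with ties broken by decreasing position. Willard's deterministic algorithm [W] maintains order-preserving labels in {1,…,N}, where N = O(n), in O(log² n) worst-case time and relabellings per update.

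An element with labels (i,j) *marks* the cell [i−1,i]×[j−1,j], which lies in column i and row j. A *toggle* marks or unmarks one cell. An update becomes O(log² n) toggles. We do the unmarkings first, so each row and column always contains at most one marked cell.

Write sw(p) and ne(p) for the lower-left and upper-right corners of a cell p. Consider the plane directed graph on {0,…,N}² with unit rightward and upward edges of weight 0, and a diagonal sw(p)→ne(p) of weight 1 for each marked cell p. Let d(u,v) be the maximum weight of a path from u to v. It is −∞ unless u ≤ v coordinatewise.

A *chain* is a set of marked cells whose diagonals lie on one path, and lis(Q) is the size of a longest chain in Q. Then L = d((0,0),(N,N)).

Write u ⊴ u′ if x(u′) ≤ x(u) and y(u′) ≥ y(u).

**Lemma 3 (crossing).** If u ⊴ u′ and v ⊴ v′, every path from u to v′ shares a vertex with every path from u′ to v. Hence

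d(u,v) + d(u′,v′) ≥ d(u,v′) + d(u′,v).

*Proof.* The first path crosses the rectangle [x(u),x(v′)]×[y(u′),y(v)] from bottom to top, and the second crosses it from left to right. So they meet. Exchanging their tails proves the inequality. ∎

A *box* is a rectangle of cells. A *walk* is a sequence of cells, each directly above or directly to the right of the previous one. A *staircase* is a nonempty sequence of vertices with strictly decreasing x and strictly increasing y. For a staircase S, let ↑S = {v : v ≥ s for some s ∈ S}.

The *level* of a marked cell is the size of a longest chain ending at it. The corners ne(p) of the cells of level j form a staircase V_j. We have V_{j+1} ⊆ ↑V_j, and a marked cell p satisfies sw(p) ∈ ↑V_j exactly when its level exceeds j.

We use two known deterministic results.

**Fact A** ([T, Chapter 8]). For a box with m marked cells, after Õ(m) preprocessing we can evaluate d(u,v) in Õ(1) time for any u on its left or bottom side and any v on its right or top side.

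Call a matrix M *supermodular* if all its mixed differences M(i,j)+M(i+1,j+1)−M(i,j+1)−M(i+1,j) are nonnegative. Its *description* consists of its first row, its first column and its nonzero mixed differences.

**Fact B** ([GGK], with signs reversed). Given descriptions of total size m of two supermodular matrices, in Õ(m) time we can build an oracle that returns any entry of their (max,+) product in Õ(1) time.

## 3. Boundary distances of a box

Fix a box with local coordinates [0,X]×[0,Y] and a set Q of marked cells in it. Its *entry vertices* are e_u = (0,u) for 0 ≤ u ≤ Y and e_u = (−u,0) for −X ≤ u ≤ 0. Thus e_u ⊴ e_{u+1}. For 0 ≤ z ≤ Y define

D_Q(u,z) = d(e_u,(X,z)) if u ≤ z, and D_Q(u,z) = z−u if u > z,

where d uses only the diagonals of Q. We drop the subscript when Q is clear.

For a row r, the increment D(u,r)−D(u,r−1) is 0 or 1. It is 1 for u ≥ r, and it is nondecreasing in u by Lemma 3. Let α(r) ≤ r be the least u for which it is 1. Then

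D(u,z) = −max(u,0) + #{r ≤ z : α(r) ≤ u}.  (1)

An unmarked row has α(r) = r. If α(r) < r, we call (α(r),r) an *arc*, so there are at most |Q| arcs. For u ≤ z, (1) says that D(u,z) counts the arcs with α(r) ≤ u < r ≤ z.

An arc *crosses* the height c ∈ [0,Y] if α(r) ≤ c < r. The number of arcs crossing c is D(c,Y), which is at most lis(Q).

For 1 ≤ r ≤ Y, (1) gives D(r−1,v)−D(r,v) = 1−#{r′ ≤ v : α(r′) = r}. The left side is nonnegative, so α takes the value r at most once. Let τ(r) ≥ r be the preimage of r, or ∞ if there is none. Then

D(r−1,v) − D(r,v) = [τ(r) > v].  (2)

The *representation* of Q stores the arcs, and the values τ(r) ≠ r, in range-searching structures. It has size Õ(|Q|) and evaluates α, τ and D in Õ(1) time.

The next lemma will let us ignore all but O(h) rows when we combine two representations.

**Lemma 4 (pruning).** Let the indices 1,…,M have keys, and let J be a set of indices. Scan J in increasing order. For each j ∈ J, choose an index ≤ j of maximum key among those not yet chosen. Let K be the set of chosen indices.

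Let J′ ⊆ J, and let Z be the set of indices whose keys exceed some threshold. Then

max_{0≤z≤M} ( |J′∩[1,z]| − |Z∩[1,z]| )

does not change when Z is replaced by Z∩K.

*Proof.* A choice is always possible, because j is still unchosen when it is scanned. Let z₀ be the last j ∈ J whose choice lies outside Z, or 0 if there is none. At that moment all of Z∩[1,z₀] has been chosen. Hence the original and modified expressions agree for z ≤ z₀.

Each later j ∈ J chooses a distinct element of Z∩K∩(z₀,j]. So for z > z₀ the modified expression is at most its value at z₀. The original expression is at most the modified one. Both maxima are therefore attained in [0,z₀]. ∎

**Lemma 5.** Let Q = Q₁∪Q₂, with Q₁ to the left and Q₂ to the right of the line x = x₀. Suppose lis(Q) ≤ h, where h ≥ 1. Given the representations of Q₁ and Q₂ and a height c, we can list the arcs of Q crossing c in Õ(h) time.

*Proof.* Subscripts 1 and 2 refer to Q₁ and Q₂, both taken in the whole box. We first build an oracle for D_Q(u,v) on the range u ≤ c ≤ v.

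For u < −x₀ we have D_Q(u,v) = D₂(u,v). For u ≥ −x₀, splitting a path at the line x = x₀ gives

D_Q(u,v) = max_z ( D₁(u,z) + D₂(z,v) ),

where max(u,0) ≤ z ≤ v. By (1) and (2), moving z from r−1 to r changes the sum by

[α₁(r) ≤ u] − [τ₂(r) > v].  (3)

This is nonnegative for r ≤ u and nonpositive for r > v. So we may let z range over all of [0,Y].

Start at z = c and move upward. By (3), gains occur only in rows of J⁺ = {r > c : α₁(r) ≤ c}. Apply Lemma 4 to the rows c+1,…,Y, with J = J⁺ and keys τ₂. Call the chosen set K⁺.

Moving downward from c reverses the signs in (3), so gains occur only in rows of J⁻ = {r ≤ c : τ₂(r) > c}. Apply Lemma 4 to the rows c,…,1, in this order, with J = J⁻ and keys −α₁. Call the chosen set K⁻.

We have |K⁺| = |J⁺| = D₁(c,Y) ≤ h and |K⁻| = |J⁻| = D₂(0,c) ≤ h. Range reporting finds J⁺ and J⁻. When j ∈ J⁺ is scanned, j itself has a key at least as large as that of any earlier row with τ₂(r) = r. So it suffices to compare j with the best stored row. This is one range-maximum query, with the chosen rows temporarily removed. The downward scan is symmetric. All four sets are thus found in Õ(h) time.

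Define

A(u,z) = #{r ∈ J⁺∪K⁻ : r ≤ z, α₁(r) ≤ u} − #{r ∈ K⁻ : α₁(r) ≤ u},

B(z,v) = #{r ∈ J⁻ : τ₂(r) > v} − #{r ∈ J⁻∪K⁺ : r ≤ z, τ₂(r) > v}.

Then A(u,z)+B(z,v) is the net gain from c to z when losses outside K⁺∪K⁻ are ignored. Lemma 4, used on each side of c, gives

D_Q(u,v) = D₁(u,c) + D₂(c,v) + max_z ( A(u,z)+B(z,v) ).  (4)

Both A and B are supermodular, with O(h) nonzero mixed differences. They depend on each of u, z, v only through its position among O(h) thresholds. Keep one representative of each position and apply Fact B. In Õ(h) time this gives an oracle for (4) with Õ(1) query time.

A row r > c ends an arc crossing c exactly when D_Q(c,r) > D_Q(c,r−1). By (4), this requires α₂(r) ≤ c, or r = τ₂(r′) for some r′ ∈ J⁻∪K⁺. We test these O(h) candidates. For each that passes, we find α_Q(r) by binary search over u ≤ c. ∎

**Proposition 6.** Suppose lis(Q) ≤ h at all times, where h ≥ 1. After Õ(1+|Q|) preprocessing, we can maintain the representation of Q in Õ(h) time per toggle. A toggle changes at most 2h values of α, and we can list them.

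*Proof.* Take a balanced binary tree over the columns. Each node stores the representation of the marked cells in its columns, and empty nodes take no space. We initialize each nonempty node using Fact A and one binary search per marked row. At a leaf, a marked cell in column i and row r gives the single arc (1−i,r).

A toggle in row c+1 changes D(u,z) only for u ≤ c < z. So α(r) is unchanged for r ≤ c, and max(α(r),c+1) is unchanged for r > c.

Process the ancestors of the toggled column from the bottom up. At each one, first set α(r) = c+1 for every old arc crossing c. Then write in the new arcs crossing c, obtained from Lemma 5. This produces the new α and modifies at most 2h values. Finally, τ can change only at the old and new values of α in the modified rows. ∎

## 4. Corridors, flux and tokens

Let S = (s₁,s₂,…) and T = (t₁,t₂,…) be staircases with T ⊆ ↑S. Their vertices are the *sources* and the *sinks*. The *corridor* Ω(S,T) is the set of cells p with sw(p) ∈ ↑S∖↑T. In Sections 4–6, all marked cells lie in one corridor Ω.

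A *scenario* is a vector ω of integer source weights. Its *gaps* are γ_i = ω_{i+1}−ω_i. For v ∈ ↑S put

F(v) = max_i ( ω_i + d(s_i,v) ).

Scenarios ω¹,…,ω^W are *ordered* if each gap γ_i^σ is nondecreasing in σ. We write F^σ for the function of scenario σ.

The *flux* of a horizontal or vertical edge with tail in ↑S is F(head)−F(tail), a nonnegative integer. Consider a cell p with sw(p) ∈ ↑S, left flux λ and bottom flux β. The longest-path recurrence says that

right flux = μ−β and top flux = μ−λ, where μ = max(λ, β, [p is marked]).  (5)

The edges not determined by (5) form the boundary of ↑S. At the corner (x(s_i),y(s_{i+1})), the entering vertical edge has flux max(γ_i,0) and the entering horizontal edge has flux max(−γ_i,0). All other boundary fluxes are zero. Thus changing one gap by ±1 changes exactly one boundary flux, by ±1.

We regard (5) as an acyclic circuit, which makes sense for arbitrary nonnegative integer inputs.

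**Lemma 7.**

(a) Changing one input of the circuit by ±1, keeping it nonnegative, changes exactly the edges crossed by one walk, each by ±1. We call this travelling change a *token*. The effect of a toggle is that of at most two tokens, sent one after the other from the toggled cell.

(b) For ordered scenarios, every vertical flux is nondecreasing in σ and every horizontal flux is nonincreasing in σ.

(c) Suppose no source has height y. Then a vertical edge in row y has flux at most 1, and flux 0 if that row is unmarked. The analogous statement holds for horizontal edges and columns.

*Proof.* (a) If λ increases by 1, then μ increases by 1 or stays the same. In the first case only the right flux changes, and in the second only the top flux changes. Decreases and changes of β are symmetric. Now use induction over the antidiagonals. A toggle changes each output of its cell by at most 1, and we may apply these two changes in turn.

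(b) This holds on the boundary of ↑S. In (5), the right flux is nondecreasing in λ and nonincreasing in β, and the top flux behaves in the opposite way. Induction completes the proof.

(c) An optimal path to the head of the edge starts below height y. Cut it at its last vertex of height y−1 and continue horizontally to the tail. This loses at most the diagonal in row y. ∎

Let Γ be the curve that starts at (N,y(s₁)), goes up to (N,y(t₁)), and then follows the boundary of ↑T through t₁,t₂,…. At its start F equals ω₁. Hence F(t_j)−ω₁ is a signed prefix sum of the fluxes along Γ.

Each edge of Γ lies on the boundary of ↑S or is the right or top edge of a cell of Ω. No edge of Γ is the left or bottom edge of a cell of Ω. So it suffices to follow a token until it leaves Ω, and the token changes at most one flux on Γ. This proves:

**Corollary 8.** Consider the vector of *output gaps* F(t_{j+1})−F(t_j). Changing one gap of ω by ±1 changes this vector by at most 1 in ℓ₁-norm. A toggle changes it by at most 2.

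We will initialize all scenarios together, using the following static oracle.

**Lemma 9.** Given m marked cells and W ordered scenarios, after Õ(m+W|S|) preprocessing we can evaluate F^σ(v), for any σ and any v ∈ ↑S, in Õ(1) time.

*Proof.* An *item* is either a source s_i, with value ω_i^σ, or a marked cell p, located at ne(p), with value F^σ(sw(p))+1. Then F^σ(v) is the largest value of an item located at a vertex ≤ v. The value of a cell is attained by a path ending with its diagonal, and that of a source by the empty path.

Let E₁ and E₂ be nonempty sets of items, with all of E₁ strictly lower than all of E₂. Let M₁(σ) and M₂(σ) be their largest values.

*Claim.* If M₂(σ) > M₁(σ) and σ < σ′, then M₂(σ′) > M₁(σ′).

Let π be a path from s_i that attains M₂(σ). Let π′ be a path from s_{i′} that attains M₁(σ′).

If i′ ≤ i, then ω_i−ω_{i′} is at least as large in scenario σ′ as in σ. Since π beats π′ in σ, it also does so in σ′.

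If i′ > i, extend both paths horizontally to x = N. By Lemma 3 they meet. The meeting vertex is lower than the end of π, so it precedes the final diagonal of π. There are two cases.

- It lies on the extension of π′, possibly at its first vertex. Following π′ and then π gives M₂(σ′) ≥ M₁(σ′)+1.
- It precedes the final diagonal of π′. Exchanging tails gives M₂(σ′)+M₁(σ) ≥ M₁(σ′)+M₂(σ).

The claim follows in both cases.

Store each vector indexed by σ as a persistent binary tree with additive offsets at its nodes. Reading an entry, adding a constant, and joining a prefix of one vector to the complementary suffix of another each take Õ(1) time. By the claim, the pointwise maximum of M₁ and M₂ is such a join, at a position found by binary search.

Sweep the items from left to right. Maintain a persistent segment tree over heights, whose nonempty nodes store the pointwise maximum of their items. The vector of a marked cell is a prefix maximum in an earlier version, plus 1. Computing and inserting it takes O(log N) joins. The vector of a source is built in O(W) time. A query reads O(log N) entries in the version for x(v). ∎

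## 5. A gate for one box

Return to the notation of Section 3. Suppose that, for each σ ∈ {1,…,W}, the left and bottom sides of the box carry nonnegative *input* fluxes. Let f^σ(u) be the total flux from e₀ to e_u. Then f^σ is nonincreasing on u ≤ 0 and nondecreasing on u ≥ 0. Rule (5) determines the *output* fluxes on the right and top sides.

Call the inputs *ordered* if f^σ(u)−f^σ(u−1) is nondecreasing in σ for every u. By Lemma 7(b), ordered scenarios give every box ordered inputs.

**Proposition 10.** Suppose lis(Q) ≤ h at all times, and the initial inputs are ordered and given by a static Õ(1)-time oracle for f^σ(u). In Õ(1+|Q|) time we can build a structure, called a *gate*, with these operations:

1. Return any input or output flux, in Õ(1) time.
2. Change one input flux of one scenario by ±1, keeping it nonnegative, and report the changed output, in Õ(1) time.
3. If the inputs are currently ordered, toggle a cell and report the changed outputs of all scenarios, in Õ(h+W) time.

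*Proof.* We treat the right side. The top side is handled by a transposed copy with the scenarios in reverse order.

Maintain D by Proposition 6. Record changes of the inputs in a prefix-sum structure, so that f^σ(u) stays available in Õ(1) time. Since (5) is the longest-path recurrence, the outputs on the right side are the consecutive differences of

g^σ(z) = max_{u≤z} ( f^σ(u) + D(u,z) ).

**The crossover tree.** Take a balanced binary tree of intervals over [−X,Y]. For a node I, call z ∈ [0,Y] *admissible* if z ≥ max I. For such z put

g_I^σ(z) = max_{u∈I} ( f^σ(u) + D(u,z) ).

Call I *plain* if no row or column of a cell of Q separates two of its consecutive entry vertices. Then D(u,z) is constant over u ∈ I for each admissible z. By the shape of f^σ, the maximum is attained at an end of I. We store only the O(|Q| log N) nodes that are not plain.

Let such a node I have children I₁ < I₂. Its *crossover* κ_I(σ) is the least admissible z with g_{I₂}^σ(z) ≥ g_{I₁}^σ(z), or ∞ if there is none. It has three properties.

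- **(K1)** The inequality holds for all z ≥ κ_I(σ). Indeed, by (1), passing from z−1 to z adds [u ≥ α(z)] to the u-th term.
- **(K2)** κ_I(σ) is the least admissible z, or ∞, or the upper end r of an arc with α(r) ∈ I. Indeed, if α(z) ∉ I, all terms of I receive the same increment at z.
- **(K3)** If the inputs are ordered, κ_I is nonincreasing in σ. Indeed, increasing σ adds a nondecreasing function of u.

We store κ_I as a list of constant runs in a balanced tree with split and join. Reading a value, or assigning one value to an interval of scenarios, takes Õ(1) time.

By (K1), one descent to a plain node evaluates g_I^σ(z) in Õ(1) time. Combining O(log N) nodes gives the maximum over any interval of indices u ≤ z. So in Õ(1) time we obtain g^σ(z), and by binary search its largest maximizer u*(z). By (1), u*(z) is nondecreasing in z. This supports operation 1.

**Construction.** Once the descendants of I are correct, one value κ_I(σ) takes Õ(1) time by binary search. If κ_I is monotone and takes j values on an interval of scenarios, binary search for the ends of its runs computes it there in Õ(j) time.

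Each arc has its lower end in O(log N) nodes. By (K2) and (K3), building the tree from the bottom up therefore takes Õ(1+|Q|) time.

**Repair after an input change.** Only one difference f^σ(a)−f^σ(a−1) changes. We recompute κ_I(σ), from the bottom up, at the O(log N) stored nodes containing both a−1 and a. In every other node, all terms shift equally.

**Repair after a toggle.** Let the toggled cell be in row c+1. Update D, and then repair the affected nodes from the bottom up.

There are O(log N) nodes that contain both c and c+1, or both entry vertices separated by the toggled column. They include every node whose plainness changes. We recompute them for every σ, in Õ(W) total time.

Any other node lies in (c,Y] or in [−X,c]. Nodes in (c,Y] are unaffected. By (1), a node I ⊆ [−X,c] is affected only if it contains the old or new value of a changed α(r). There are O(h log N) such nodes.

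Consider one of them. Since D(·,z) is unchanged for z ≤ c, the scenarios with κ_I(σ) ≤ c keep their crossovers. By (K3), the remaining scenarios form a prefix, which binary search finds. Their new crossovers still exceed c. By (K2), each is ∞ or the upper end of an arc that starts in I and *crosses c*. At most h arcs cross c, and each is counted in O(log N) nodes. So recomputing all these runs takes Õ(h) time in total.

**Reporting the changed outputs.** Fix a scenario. Let U be an upward-closed set of pairs (u,z) with an Õ(1)-time membership test. We use this observation:

(∗) Adding the indicator of U to the integer matrix f(u)+D(u,z) raises g(z) by [(u*(z),z) ∈ U]. Since u* is nondecreasing, this is the indicator of a suffix, which we find by binary search in Õ(1) time.

An input change adds ±[u ≥ a] and a constant to f. Apply (∗) to whichever of the old and new states has the smaller value of f(a)−f(a−1). The only output on the right side that can change is the one where the suffix begins.

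For a toggle of the cell p, let D⁺ and D⁻ be the matrices with and without p. Then D⁺−D⁻ is the indicator of a set C of pairs, all satisfying u ≤ c < z.

*Claim.* If (u₁,z₁) ≤ (u,z) ≤ (u₂,z₂) and both outer pairs lie in C, then (u,z) ∈ C.

Take an optimal path π for D⁻(u,z). It crosses row c+1 by a vertical edge. Suppose this edge is to the right of p, and take an optimal path π₁ for D⁺(u₁,z₁). This path uses the diagonal of p. Apply Lemma 3 to the parts of the two paths before row c+1, and again to the parts after it. The paths meet in both.

Between the two meeting vertices, π₁ is strictly heavier than π. Otherwise rerouting π₁ along π would avoid p at no loss, contradicting (u₁,z₁) ∈ C. Rerouting π along π₁ now shows (u,z) ∈ C. If the edge is to the left of p, use (u₂,z₂) instead. This proves the claim.

Let U be the upward closure of C. By the claim, U′ = U∖C is also upward closed, and

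D⁻ + 1_U = D⁺ + 1_{U′}.

Apply (∗) to the state without p and the set U, and to the state with p and the set U′. This expresses the change of g as a difference of two known suffix indicators, and so identifies the changed outputs.

It remains to test membership. By (1), each pair (α⁺(r),r) with α⁺(r) < α⁻(r) lies in C, and every pair of C dominates one of these O(h) pairs. After Õ(h) preprocessing, shared by all scenarios, membership in U is thus a prefix-minimum query. Membership in C is tested by evaluating D⁺ and D⁻. Reporting takes Õ(h+W) time in total. ∎

## 6. Maintaining a corridor

Let Ω = Ω(S,T) initially contain m marked cells, and let H bound the size of a chain. For an integer b ≥ 1 put

k = 1 + H/b + m/b².

**Lemma 11.** In Õ(m+|S|+k|T|+k²) time we can partition Ω into boxes so that:

(i) each box contains no chain of more than b cells;

(ii) the rows of each box contain at most b² marked cells of Ω, and so do its columns;

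(iii) every walk in Ω visits O(k log N) boxes.

*Proof.* Cut Ω along the boundaries of ↑V_b, ↑V_{2b}, …. This gives at most 1+H/b *bands*, each containing at most b levels. A walk visits each band in one contiguous stretch. The bands have O(m+|S|+k|T|) corners in total.

A band is a difference of two upward-closed sets of cells. So it contains every cell that lies, coordinatewise, between two of its cells. Its column sections are intervals whose ends are nonincreasing from left to right.

Going from left to right, greedily group the nonempty columns into maximal *slabs* of consecutive columns whose sections share a row. Every column visited by a walk in the band has the walk's starting row in its section. By maximality, the walk visits at most two slabs.

Cut each slab along the top of a common row. This gives at most two Young diagrams, one of them rotated by 180°. From a diagram, remove the box spanned by its anchor corner and its median outer corner. Two diagrams remain, each with at most half as many outer corners, and we recurse on both. One lies above and to the left of the other, so a walk visits at most one of them.

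Thus a walk visits O(log N) boxes per band. The number of boxes is linear in the number of corners, and (i) holds.

To obtain (ii), cut along O(m/b²) horizontal and vertical lines. Each line adds at most one box to a walk, so (iii) holds. The cells of Ω in one row or column form a walk, so each line cuts Õ(k) boxes. The lines therefore create Õ(k²) further boxes. ∎

**Proposition 12.** Consider W ordered scenarios on Ω. Suppose that chains never have more than H cells, that at most H toggles occur, and that b² ≥ max(H, W|S|). After Õ(m+W|S|+k|T|+k²) preprocessing, we can perform the following in deterministic worst-case time:

1. return F^σ(t_j)−ω₁^σ, in Õ(1) time;
2. toggle a cell of Ω, in Õ(b+Wk) time;
3. if W = 1, change one gap by ±1, in Õ(k) time.

*Proof.* Build the oracle of Lemma 9, the partition of Lemma 11, and a gate with h = 6b for every box. Between operations, every gate will hold the true fluxes. In particular, its inputs are then ordered.

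**Passing tokens.** A gap change creates one token on the boundary of ↑S. A toggle is applied to the gate of its box, in Õ(b+W) time. By Lemma 7(a), it creates at most two tokens per scenario on the outputs of that gate.

We move the tokens one at a time. If a token's edge is the left or bottom edge of a cell of Ω, we locate that cell's box and apply operation 2 of its gate. This gives the token's next edge. Otherwise the token stops, and we record it if its edge lies on Γ.

Inputs stay nonnegative, because each change moves an input toward a nonnegative output or boundary flux. By Lemma 7(a), a token follows a walk, so it costs Õ(k) time. When all tokens have stopped, every gate obeys (5), and all inputs agree with the adjacent outputs or boundary fluxes. The circuit is acyclic, so these are the true fluxes.

To answer a query, take its initial value from Lemma 9 and add the signed prefix sum of the tokens recorded on Γ for that scenario.

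**Keeping chains short.** The *load* of a box is the number of its currently marked cells that were marked after initialization. We keep all loads at most 5b. By Lemma 11(i), this justifies h = 6b.

When a load reaches 4b, and the box is not already being split, we finish the current operation and freeze the state. We then start splitting the box by a vertical line that leaves load 2b on each side. We show below that the split finishes within b further toggles in that box.

The two halves then enter service with loads at most 3b. Hence every box receives at least b toggles before its own split starts, and there are at most H/b splits. Each split adds at most one box to a walk, so (iii) is preserved.

**Building the halves.** By (ii) and H ≤ b², the rows and columns of the box contain O(b²) marked cells of Ω. By Lemma 7(c), each side of a half therefore has nonzero flux only on two kinds of edges.

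- There are at most |S| edges at source coordinates. We read their fluxes in all W scenarios.
- There are O(b²) other edges in marked rows or columns. Their fluxes are 0 or 1 and are monotone in σ, so one binary search describes each.

We read these fluxes from the frozen gate. For the dividing line, we first build the gate of the left half and read its outputs. The inputs f^σ(u) of each half are then two-dimensional range sums over O(b²+W|S|) = O(b²) weighted points. This gives the static oracles required by Proposition 10, so both gates are built in Õ(b²) time.

**Scheduling the split.** The old gate stays in service and logs its operations. After construction, the halves replay the log, passing tokens from the left half to the right. Replaying a token costs Õ(1), and replaying a toggle costs Õ(b+W). At a replayed toggle, both halves hold the true fluxes of that moment, so their inputs are ordered.

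Whenever we log an operation, we advance this background job by the worst-case cost of replaying it. For a toggle, we also advance it by a 1/b fraction of the construction cost. The job thus catches up within b toggles, and the halves then replace the box. The extra work fits within the stated bounds. ∎

## 7. Proofs of the theorems

### Proof of Theorem 2

Use epochs of G = ⌊(L+n^{2/3})/4⌋ updates, with L and n measured at the start of the epoch. Apply Proposition 12 to the whole grid, with S = {(0,0)}, T = {(N,N)} and W = 1.

Choose H = L+Θ(G log² n), large enough to bound both the number of toggles and the size of every chain. Set b = ⌈√H⌉. Since H = Ω(n^{2/3}), we have k = O(√H).

Preprocessing takes Õ(n) time, which contributes Õ(n/G) = Õ(n^{1/3}) per update. A toggle takes Õ(√H) = Õ(√L+n^{1/3}) time. The answer is the value at the single sink. ∎

### Proof of Theorem 1

Set

w = ⌈n^{3/5}⌉, H = 2w, b = ⌈n^{2/5}⌉.

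An epoch has Θ(w/log² n) updates, with the constant chosen so that it contains at most w/4 toggles.

**Separators.** Compute the levels at the start of the epoch, and let Λ be their number. Call ρ ∈ {1,…,w} *good* if

Σ_{j ≡ ρ (mod w)} |V_j| ≤ 2n/w.

At least w/2 residues are good. Choose a good ρ uniformly at random.

Let S₁,…,S_q be the staircases V_ρ, V_{ρ+w}, … with index at most Λ. Put S₀ = {(0,0)} and S_{q+1} = {(N,N)}. These vertices stay fixed throughout the epoch, even if their cells are unmarked. We have

Σ_i |S_i| = O(n^{2/5}).  (6)

Define val₀(0,0) = 0 and, for t ∈ S_{i+1},

val_{i+1}(t) = max_{s∈S_i} ( val_i(s) + d(s,t) ).  (7)

These values are finite because S_{i+1} ⊆ ↑S_i. We report val_{q+1}(N,N). This is the largest weight of a path that visits every S_i, so it never exceeds L.

**Success probability.** Fix a moment in the epoch and a longest chain at that moment. Neither depends on ρ. Suppose there have been a markings and r unmarkings, so a+r ≤ w/4.

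The chain has at least Λ−r cells, and at least Λ−r−a of them were marked initially. These cells have distinct initial levels. So the chain misses at most w/4 of the initial levels.

With probability at least 1/2, no missed level is congruent to ρ modulo w. In that case a path through the chain visits every S_i, and the answer is exact. We run O(c log n) independent copies and report the maximum, which makes the error probability at most n^{−c}.

**Data structures.** The corridors Ω_i = Ω(S_i,S_{i+1}), for 0 ≤ i ≤ q, partition the cells. A path from S_i to S_{i+1} uses diagonals only in Ω_i, because no vertex of a staircase dominates another.

Each corridor initially contains at most w levels, so its chains never exceed H cells. If it initially has m_i marked cells, its parameter in Proposition 12 is

k_i = 1 + H/b + m_i/b² = O(n^{1/5}).

We apply Proposition 12 to each corridor in one of two ways.

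- Ω_i is *heavy* if |S_i| > n^{1/5}. We use the single scenario ω = val_i.
- Ω_i is *light* otherwise. We use the W = |S_i| fixed scenarios ω_j^σ = −H|j−σ|.

The scenarios of a light corridor are ordered, since γ_j^σ equals −H for σ ≤ j and H for σ > j. If s_σ ≤ t, then F^σ(t) = d(s_σ,t), because every other source contributes at most 0. So a light corridor gives Õ(1)-time access to every distance in (7).

In both cases W|S_i| = O(n^{2/5}), so b² ≥ max(H,W|S_i|) for large n. Also W ≤ n^{1/5}, so a toggle in any corridor costs

Õ(b+Wk_i) = Õ(n^{2/5}).

**Processing a toggle.** Find the corridor containing the cell by binary search, and apply the toggle there. Then evaluate (7) for this corridor and all later ones, in order. By Corollary 8 and induction, the gap vector of each val_i changes by at most 2 in ℓ₁-norm.

For a heavy corridor, apply these at most two unit gap changes and read all sinks. This takes Õ(k_i+|S_{i+1}|) time. Since the corridor is heavy, k_i = O(|S_i|).

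For a light corridor, the largest maximizing source index in (7) is nondecreasing in the sink index. To see this, suppose sinks t ⊴ t′ had distinct largest maximizers s′ and s, respectively, with s ⊴ s′. Since s′ is optimal for t, Lemma 3 makes s′ at least as good as s for t′, a contradiction. We can therefore solve the middle sink by a scan and recurse on both sides. This evaluates (7) in Õ(|S_i|+|S_{i+1}|) time.

Each corridor thus costs Õ(|S_i|+|S_{i+1}|). By (6), the total is Õ(n^{2/5}).

**Preprocessing.** Build the corridors in order, evaluating (7) as we go. By Proposition 12 and (6), the total time is

Õ( Σ_i ( m_i + n^{1/5}|S_i| + n^{1/5}|S_{i+1}| + n^{2/5} ) ) = Õ(n).

Rebuilding therefore adds Õ(n/w) = Õ(n^{2/5}) worst-case time per update. An update consists of O(log² n) toggles in each of O(log n) copies, so the worst-case update time is Õ(n^{2/5}). ∎
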